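\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,url}
\usepackage{enumerate}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Hom}{\mathrm{Hom}}
\theoremstyle{plain}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lemm}[theo]{\bf Lemma}
\newtheorem{prop}[theo]{\bf Proposition}
\newtheorem{coro}[theo]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\bf Remark}
\newtheorem{exem}[theo]{\bf Example}
\newtheorem{defi}[theo]{\bf Definition}

\begin{document}
\title{A converse to the persistence theorem for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the converse of the Hirsch-Pugh-Shub theorem for foliations of closed manifolds. If a transitive or volume preserving diffeomorphism has a $C^1$-persistent invariant foliation, then it is normally hyperbolic to this foliation. For an arbitrary diffeomorphism, a plaque-expansive invariant foliation is $C^1$-persistent if and only if it is normally hyperbolic.

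Both results follow from a foliated version of the $C^1$-stability conjecture, which assumes persistence only. A persistent foliation is normally hyperbolic over the nonwandering set, except at finitely many hyperbolic basic sets, and it satisfies a strong transversality condition.
\end{abstract}
{\footnotesize\tableofcontents}

\section*{Introduction}
The standard way to show that an invariant foliation survives a perturbation is the theorem of M. Hirsch, C. Pugh and M. Shub \cite{HPS}: a foliation which is normally hyperbolic and plaque-expansive is $C^1$-persistent. P. Berger \cite{Be1} extended it to endomorphisms, to complex laminations and to non-compact laminations. It underlies much of the perturbative theory of partial hyperbolicity (see for instance \cite{BB,LMS,WW}).

Here a foliation preserved by $f$ is \emph{$C^1$-persistent} if every diffeomorphism $C^1$-close to $f$ preserves a nearby foliation, and permutes its leaves in the same way as $f$. It is \emph{normally hyperbolic} if its normal bundle is the sum of a contracted and an expanded part, whose rates are sharper than those along the leaves. \emph{Plaque-expansiveness} is expansiveness transversally to the leaves. Precise definitions are in Section \ref{sec:def}.

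This article asks whether normal hyperbolicity is \emph{necessary} for persistence. Two cases are known, both due to R. Ma\~n\'e. For the foliation by points, persistence is structural stability. It implies Axiom A and strong transversality \cite{Ma88}, which is the converse of Robinson's theorem \cite{Ro}. A single compact invariant submanifold is normally hyperbolic if it is persistent and uniformly locally maximal \cite{Ma78}. We do not know of an earlier result for foliations of positive dimension. Some hypothesis is needed for a global statement, since Berger \cite{Be2} found persistent laminations which are normally hyperbolic only over the nonwandering set.

Throughout, $f$ is a $C^1$-diffeomorphism of a closed connected manifold $M$, and $\F$ is a foliation preserved by $f$ with $0<\dim\F<\dim M$. The leaves are $C^1$ and their tangent planes vary continuously. No transverse regularity is assumed.

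Our first result concerns recurrent dynamics.

\begin{theo}\label{thA}
Suppose that every point of $M$ is nonwandering, as is the case when $f$ is transitive or preserves a volume. If $\F$ is $C^1$-persistent, then $f$ is normally hyperbolic to $\F$.
\end{theo}

The second one needs no recurrence, and turns the Hirsch-Pugh-Shub theorem into an equivalence.

\begin{theo}\label{thB}
Suppose that $f$ is plaque-expansive at $\F$. Then $\F$ is $C^1$-persistent if and only if $f$ is normally hyperbolic to $\F$.
\end{theo}

A normally hyperbolic foliation of class $C^1$ is plaque-expansive, hence persistent \cite{HPS}. So Theorem \ref{thA} also gives an equivalence:

\begin{coro}\label{corC}
If $\F$ is of class $C^1$ and every point is nonwandering, then $\F$ is $C^1$-persistent if and only if it is normally hyperbolic.
\end{coro}

Both theorems are deduced from Theorem \ref{Main}, whose only hypothesis is persistence. It is the analogue, for leaves of positive dimension, of Ma\~n\'e's solution of the stability conjecture.

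\begin{rema}
We do not assume that the continuation of the foliation is unique, nor that it depends continuously on the perturbation. Our results do not depend on whether normal hyperbolicity implies plaque-expansiveness, a question raised in \cite{HPS,Be1}. We do not treat laminations which are proper subsets of $M$, nor endomorphisms. For the stability problem of the latter, see \cite{BR,BK}.
\end{rema}

Here are two applications.

\begin{exem}
Let $f$ be volume preserving, with a dominated splitting $E\oplus E'$ into nonzero bundles, where $E$ is uniformly contracted. The strong stable foliation tangent to $E$ has a canonical continuation for every perturbation. By Theorem \ref{thA}, it is persistent only if $E'$ is uniformly expanded. Thus the only persistent strong stable foliations of conservative diffeomorphisms are the stable foliations of Anosov diffeomorphisms.
\end{exem}

\begin{exem}
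Let $f$ be a volume preserving diffeomorphism which permutes the fibers of a smooth fibration $M\to M_0$. By Corollary \ref{corC}, the foliation by fibers is persistent exactly when the induced map of $M_0$ is Anosov, with contraction and expansion sharper than those along the fibers.
\end{exem}

The proof has three steps. In Section \ref{sec:dom} we show that $T\F$ is the middle bundle of a dominated splitting. We use the perturbations of periodic cocycles of \cite{BDP,BGV}, and then the integrability of the perturbed plane field, through a small scale perturbation similar to those of \cite{DW}.

In Section \ref{sec:star} we show that no nearby diffeomorphism has a periodic point with a normal eigenvalue of modulus one. For the foliation by points this is proved by counting periodic points \cite{Fr}. That method is not available here, because a periodic leaf need not contain a periodic point and a leaf conjugacy does not preserve orbits. We use instead the Cantor-Bendixson rank of the set of periodic plaques.

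In Section \ref{sec:dec} we run, in the normal bundle, the induction on the index which goes back to Ma\~n\'e \cite{Ma88}, Aoki \cite{Ao} and Hayashi \cite{Ha92,Ha97}.

\section{Persistence of foliations}\label{sec:def}
\subsection{Definitions}
We fix a Riemannian metric on $M$, and put $d:=\dim M$ and $c:=\dim\F$. A \emph{foliation} is a $C^1$-embedded lamination, in the sense of \cite{Be1}, whose support is $M$. Thus $M$ is covered by charts modeled on products $D^c\times\Sigma$, whose inverses are $C^1$ immersions on each plaque $D^c\times\{t\}$, with a derivative continuous in both variables. A \emph{leaf path} is a continuous path contained in a leaf. Two planes are \emph{$\eta$-close} if their angle is at most $\eta$.

\begin{defi}\label{def:pers}
The foliation $\F$ is \emph{$C^1$-persistent} if for every $\eta>0$ there is an open $C^1$-neighborhood $\U_\eta$ of $f$ with the following property. Each $g\in\U_\eta$ preserves a foliation $\F_g$, and there is a homeomorphism $h$ of $M$, sending the leaves of $\F$ onto those of $\F_g$, such that for every $x\in M$:
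\begin{itemize}
\item[(P1)] the planes $T_x\F_g$ and $T_x\F$ are $\eta$-close,
\item[(P2)] $d(h(x),x)<\eta$, and $h^{-1}\circ g\circ h(x)$ is joined to $f(x)$ by a leaf path of $\F$ of diameter less than $\eta$.
\end{itemize}
\end{defi}

This follows from persistence as an embedded lamination in the sense of \cite{Be1}, and it is what the theorem of \cite{HPS} provides. If $\F$ is persistent for $f$, it is persistent for $f^{-1}$.

For small $\eta$, property (P1) implies that the leaves of $\F_g$ are locally graphs of uniform size and small slope. In particular, the endpoints of a leaf path of $\F_g$ of small diameter $\delta$ are at leaf distance at most $2\delta$.

\subsection{Normal hyperbolicity}
Let $K$ be a compact invariant set. A splitting $T_KM=E_1\oplus\dots\oplus E_k$ into continuous invariant subbundles is \emph{$m$-dominated} if
\[\|Tf^m|E_i(x)\|\cdot\|(Tf^m|E_j(x))^{-1}\|\le 1/2\qquad\text{for all }x\in K\text{ and }i<j.\]
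It is \emph{dominated} if this holds for some $m$. The dimensions of the bundles are locally constant, and we allow some of them to be zero.

We use the following standard facts (see \cite[Appendix B]{BDV}). The $m$-domination passes to limits. A dominated splitting has a continuation along the orbits of nearby diffeomorphisms which stay near $K$. The last bundles of two dominated splittings are nested, and so are the first ones. Among the dominated splittings over $K$ with constant dimensions, there is a finest one.

\begin{defi}
The diffeomorphism $f$ is \emph{normally hyperbolic to $\F$ over $K$} if there is a dominated splitting $T_KM=N^-\oplus T\F\oplus N^+$ with $N^-$ uniformly contracted and $N^+$ uniformly expanded. When $K=M$ we say that $f$ is \emph{normally hyperbolic to $\F$}.
\end{defi}

\subsection{Plaque-expansiveness}
A sequence $(x_t)_{t\in\Z}$ is an \emph{$\epsilon$-pseudo-orbit respecting $\F$} if $f(x_t)$ and $x_{t+1}$ lie in a plaque of diameter less than $\epsilon$ for every $t$. The map $f$ is \emph{plaque-expansive at $\F$} if there is $\epsilon>0$ such that any two such pseudo-orbits $(x_t)$ and $(y_t)$, with $d(x_t,y_t)<\epsilon$ for every $t$, have $x_0$ and $y_0$ in one small plaque.

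\subsection{Results used in the proofs}
Besides the stable manifold theorem and the basic theory of hyperbolic sets, we use the following results. A \emph{basic set} is a transitive, locally maximal hyperbolic set.

\medskip\noindent\textbf{Franks' lemma} \cite{Fr}. \emph{For each neighborhood $\U$ of $f$ there are $\epsilon>0$ and a neighborhood $\U'$ of $f$ as follows. For $g\in\U'$ and a finite set $X$, every $\epsilon$-perturbation of $Tg$ along $X$ is the differential of some $g'\in\U$. One can take $g'=g$ on $X$ and outside a given neighborhood of $X$, and $g'$ linear in exponential charts near $X$.}

\medskip\noindent\textbf{Closing lemmas} \cite{Pu,Ma82}. \emph{Each nonwandering point of $f$ is a limit of periodic points of diffeomorphisms $g_n\to f$. Each ergodic measure of $f$ is a weak limit of measures equidistributed on periodic orbits of diffeomorphisms $g_n\to f$.}

\medskip\noindent\textbf{Theorem of Bonatti, Gourmelon and Vivier} \cite{BGV}. \emph{Given $d$, $C$ and $\epsilon$, there are $m$ and $n_0$ as follows. Consider a periodic sequence of isomorphisms of Euclidean spaces of dimension at most $d$, bounded by $C$ together with their inverses, with period at least $n_0$. Either it has a non-trivial $m$-dominated splitting, or it has an $\epsilon$-perturbation whose return map has all its eigenvalues of the same modulus.}

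\medskip\noindent\textbf{Ma\~n\'e's lemma} \cite[Lemma II.3]{Ma82}. \emph{Consider a family of periodic sequences of isomorphisms of Euclidean spaces of dimension at most $d$, uniformly bounded together with their inverses. Suppose that, for some $\epsilon>0$, all their $\epsilon$-perturbations with the same period are hyperbolic. Then there are $m$, $C$ and $\lambda<1$ such that the splittings $E^s\oplus E^u$ are $m$-dominated, and each sequence $A$ of period $\pi\ge m$ satisfies, from every initial time,}
\begin{equation}\label{period}
\prod_{i=0}^{[\pi/m]-1}\|A^m|E^s_{im}\|\le C\lambda^{[\pi/m]},\qquad
\prod_{i=0}^{[\pi/m]-1}\|A^{-m}|E^u_{-im}\|\le C\lambda^{[\pi/m]}.
\end{equation}

\medskip\noindent\textbf{Hayashi's connecting lemma} \cite{Ha97}, see also \cite{WX}. \emph{Let $\Lambda$ be a basic set of $f$ with isolating neighborhood $U$. Suppose that there is a sequence of finite orbit segments, none contained in $U$, whose two endpoints converge to $\Lambda$. Then there is $g$ arbitrarily $C^1$-close to $f$, equal to $f$ near $\Lambda$, with a point in $W^s(\Lambda)\cap W^u(\Lambda)\setminus\Lambda$.}

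\medskip\noindent\textbf{Theorem of Bonatti, Gan and Yang} \cite{BGY}, stated for the inverse map. \emph{Let the homoclinic class of a hyperbolic periodic point $p$ have a dominated splitting $E\oplus G$, where $G$ is uniformly expanded and has the unstable dimension of $p$. If the first inequality of \eqref{period} holds, with uniform constants, for the periodic orbits homoclinically related to $p$, then the class is hyperbolic.}

\medskip\noindent\textbf{Theorem of Sacker and Sell} \cite{SS}. \emph{Consider an automorphism of a vector bundle over a compact metric space, with no nonzero bounded orbit. If each fiber is spanned by its forward bounded and its backward bounded vectors, then the automorphism is uniformly hyperbolic.}

\section{Main theorem}
\subsection{Statement}
Let $\Omega$ be the nonwandering set of $f$. Suppose that $T_\Omega M=N^-\oplus T\F\oplus N^+$ is dominated, and extend $N^\pm$ continuously near $\Omega$. Every orbit converges to $\Omega$ in both directions of time. By the cone criterion, for every $x\in M$ there are unique subspaces $E^{ss}(x)\subset E^{cs}(x)$ of $T_xM$ whose forward iterates converge to $N^-$ and to $N^-\oplus T\F$. The forward iterates of a vector outside $E^{cs}(x)$ converge in direction to $N^+$. It follows that $E^{cs}(x)=E^{ss}(x)\oplus T_x\F$. Using $f^{-1}$, we define in the same way $E^{cu}(x)=T_x\F\oplus E^{uu}(x)$.

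A basic set is \emph{exceptional of stable type} if its stable bundle strictly contains $N^-\oplus T\F$. It is \emph{exceptional of unstable type} if its unstable bundle strictly contains $T\F\oplus N^+$.

A \emph{cycle} through basic sets $\Lambda_1,\dots,\Lambda_l$, with $l\ge1$, is a family of points $x_s$ outside their union such that $\alpha(x_s)\subset\Lambda_s$ and $\omega(x_s)\subset\Lambda_{s+1}$, for $s\in\Z/l\Z$.

\begin{theo}\label{Main}
If $\F$ is $C^1$-persistent, then the following properties hold.
\begin{enumerate}
\item There is a dominated splitting $T_\Omega M=N^-\oplus T\F\oplus N^+$.
\item For every $x\in M$, we have $E^{cs}(x)+E^{cu}(x)=T_xM$.
\item The set $\Omega$ is the disjoint union of a compact invariant set $\Omega_0$, over which $f$ is normally hyperbolic to $\F$, and of finitely many exceptional basic sets. There is no cycle through exceptional sets of the same type.
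\item Each periodic point $q$ of an exceptional set $\Lambda$ lies in a plaque which meets $\Lambda$ only at $q$.
\end{enumerate}
\end{theo}

\begin{rema}
Conclusion 3 plays the role of Axiom A, and conclusion 2 that of the strong transversality condition. Conclusions 1 and 2 use only (P1): they hold as soon as all perturbations of $f$ preserve some foliation with nearby tangent planes.
\end{rema}

\begin{rema}
The model for an exceptional set is the source of Smale's derived-from-Anosov map of the torus, endowed with its strong unstable foliation. This model explains the form of conclusions 3 and 4. We neither prove nor use its persistence.
\end{rema}

\begin{proof}[Proof of Theorem \ref{thA}]
The manifold $M=\Omega$ is connected, so it is equal to $\Omega_0$ or to one exceptional set. The second case is excluded by conclusion 4, because a basic set has periodic points and $c>0$.
\end{proof}

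\subsection{Plaque-expansiveness implies normal hyperbolicity}
We now deduce Theorem \ref{thB} from Theorem \ref{Main}. That normal hyperbolicity and plaque-expansiveness imply persistence is proved in \cite{HPS}. So we assume that $\F$ is persistent and plaque-expansive.

A \emph{stable disk at $x$} is a $C^1$ disk $D^s$ through $x$ such that $\sup_{t\ge0}d(f^ty,f^tx)$ tends to $0$ as $y\to x$ in $D^s$. \emph{Unstable disks} are defined with $f^{-1}$.

\begin{lemm}\label{disks}
Let $D^s$ and $D^u$ be a stable and an unstable disk at $x$. Put $V^s:=T_xD^s+T_x\F$ and $V^u:=T_xD^u+T_x\F$. If $V^s+V^u=T_xM$, then $V^s\cap V^u=T_x\F$.
\end{lemm}
\begin{proof}
Take smooth coordinates in which $x=0$ and $T_x\F=\R^c\times\{0\}$, and let $p$ be the projection onto $\R^{d-c}$. For $z$ near $0$, let $P(z)$ be the point where the plaque of $z$ meets $\{0\}\times\R^{d-c}$. The map $P$ is continuous. As $T\F$ is continuous, $P(z)=p(z)+o(\|z\|)$. Hence the continuous map
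\[\Phi:(a,b)\in D^u\times D^s\mapsto P(a)-P(b)\]
is differentiable at $(0,0)$, and its differential is onto. Let $\sigma$ be a right inverse of this differential.

If the conclusion fails, the kernel of the differential contains a vector $v=(v^u,v^s)$ with $p(v^u)\neq0$. Fix a small $\epsilon>0$. For small $\tau>0$, the map $y\mapsto y-\Phi(\tau v+\sigma y)$ sends the ball of radius $\epsilon\tau$ into itself. By Brouwer's theorem it has a fixed point. We obtain $a\in D^u$ and $b\in D^s$, arbitrarily close to $x$, with $P(a)=P(b)\ne0$.

The past orbit of $a$ followed by the future orbit of $b$ is a pseudo-orbit respecting $\F$. It stays arbitrarily close to the orbit of $x$, but $b$ is not in the plaque of $x$. This contradicts plaque-expansiveness.
\end{proof}

Each $\alpha$- or $\omega$-limit set lies in a single piece of the decomposition of $\Omega$. If $\omega(x)\subset\Omega_0$, the Hadamard-Perron theorem gives a stable disk at $x$ tangent to $E^{ss}(x)$. If $\omega(x)$ lies in an exceptional set of stable type, the stable manifold of $x$ gives a stable disk whose tangent space strictly contains $E^{cs}(x)$. The symmetric statements hold for $\alpha(x)$.

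\medskip\noindent\underline{There is no exceptional set.} Let $\Lambda$ be exceptional of stable type, and let $q\in\Lambda$ be periodic. By conclusion 4, there is $y\notin\Lambda$ in a small plaque of $q$. Since $T\F$ is contracted on $\Lambda$, the orbit of $y$ converges to the orbit of $q$. As $\Lambda$ is open in $\Omega$, the point $y$ is not in $\Omega$.

Suppose that $\alpha(y)$ lies in $\Omega_0$ or in an exceptional set of unstable type. Then there are disks at $y$ with $V^u\supset E^{cu}(y)$ and $V^s\supsetneq E^{cs}(y)$. By conclusion 2, we have $V^s+V^u=T_yM$ and
\[\dim(V^s\cap V^u)>\dim\big(E^{cs}(y)\cap E^{cu}(y)\big)\ge c,\]
which contradicts Lemma \ref{disks}.

So every exceptional set of stable type receives an orbit, lying outside $\Omega$, from an exceptional set of stable type. These sets are finite in number, so if there is one there is a cycle. This contradicts conclusion 3. The unstable type is excluded by considering $f^{-1}$. Thus $\Omega=\Omega_0$.

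\medskip\noindent\underline{Uniformity.} By conclusion 2 and Lemma \ref{disks}, for every $x\in M$,
\[T_xM=E^{ss}(x)\oplus T_x\F\oplus E^{uu}(x).\]
Let $\nu:=TM/T\F$, and let $\nu^-_x$ and $\nu^+_x$ be the images of $E^{ss}(x)$ and $E^{uu}(x)$ in $\nu_x$. As $f$ is normally hyperbolic over $\Omega$, the vectors of $\nu^-_x$ tend to zero under forward iteration, and the other vectors of $\nu_x$ are forward unbounded. By domination over $\Omega$, the same is true of the subspace $\Hom(T_x\F,\nu^-_x)$ for the action of $Tf$ on $\Hom(T\F,\nu)$. The symmetric statements hold for $\nu^+_x$ and backward iteration.

By the theorem of Sacker and Sell, the actions of $Tf$ on $\nu$ and on $\Hom(T\F,\nu)$ are uniformly hyperbolic over $M$. The first fact says that $\nu^-$ and $\nu^+$ are continuous, and uniformly contracted and expanded. The second says that $\nu^-$, $T\F$, $\nu^+$ satisfy the domination inequalities. By the usual graph transform, $\nu^-$ and $\nu^+$ then lift to continuous invariant subbundles of $TM$. So $f$ is normally hyperbolic to $\F$. \qed

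\medskip
The rest of the article is the proof of Theorem \ref{Main}. From now on $\F$ is $C^1$-persistent.

\section{Proof of the domination}\label{sec:dom}
\subsection{The setting}
Let $\mathcal K$ be the family of Hausdorff limits of periodic orbits $O_n$ of diffeomorphisms $g_n\to f$. This family is compact, by a diagonal argument. Thus its union $Z$ is a compact $f$-invariant set. By the closing lemma, $Z$ contains $\Omega$. By construction, the periodic orbits of any $g$ close to $f$ lie in a small neighborhood of $Z$.

The following elementary lemma locates the planes which stay close to $T\F$.

\begin{lemm}\label{flag}
For every $\theta>0$ there is $\eta>0$ as follows. Let $(A_t)_{t\ge0}$ be a sequence of isomorphisms between Euclidean spaces, which preserves splittings $E_t\oplus G_t$ with angles at least $\theta$. Put $A^t:=A_{t-1}\cdots A_0$ and suppose that $\|A^t|E_0\|\cdot\|(A^t|G_0)^{-1}\|\to0$. Let $T'_t\subset E_t$ and $T''_t\subset G_t$ be subspaces of dimensions $c'$ and $c''$.

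If $P$ has dimension $c'+c''$, and $A^tP$ is $\eta$-close to $T'_t\oplus T''_t$ for all large $t$, then $\dim(P\cap E_0)\ge c'$.
\end{lemm}
\begin{proof}
Let $P'$ be a complement of $P\cap E_0$ in $P$. It is a graph over a subspace of $G_0$, so the unit vectors of $A^tP'$ converge uniformly to $G_t$. They are also $\eta$-close to $T'_t\oplus T''_t$, hence $O(\eta)$-close to $T''_t$ for large $t$. Therefore $\dim P'\le c''$.
\end{proof}

In the next two subsections we fix $K\in\mathcal K$ and its finest dominated splitting $E_1\oplus\dots\oplus E_k$. We write $E_{\le i}:=E_1\oplus\dots\oplus E_i$, and define $E_{\ge i}$ similarly.

\subsection{The tangent bundle of the foliation is a sum of dominated bundles}
\begin{lemm}\label{blocks}
There is $I\subset\{1,\dots,k\}$ such that $T\F=\bigoplus_{i\in I}E_i$ over $K$.
\end{lemm}
\begin{proof}
Let $O_n\to K$ be periodic orbits of $g_n\to f$. Choose the foliations $\F_{g_n}$ so that $T\F_{g_n}\to T\F$ uniformly. For large $n$, the splitting has a continuation $\bigoplus_jE_j^n$ over $O_n$. The return map has disjoint spectra on these bundles. So the invariant bundle $T\F_{g_n}|O_n$ is the direct sum of its intersections with them. Passing to the limit along a subsequence, we get
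\[T\F=T_1\oplus\dots\oplus T_k\quad\text{over }K,\]
where $T_j\subset E_j$ has constant dimension. Suppose that $0\ne T_i\ne E_i$ for some $i$. Fix $\eta>0$, small compared with the angles of the splitting. The constants in $O(\eta)$ below depend only on these angles.

\medskip\noindent\underline{A conformal return map.} We claim that there is $g\in\U_\eta$, with a periodic orbit $O$ as close as we wish to $K$, such that the return map on the continuation of $E_i$ has all its eigenvalues of the same modulus.

If the periods of the $O_n$ are bounded, then $K$ is a periodic orbit of $f$. Its finest dominated splitting is given by the moduli of the eigenvalues, and we take $g=f$. Otherwise we may assume that the periods tend to infinity. For any fixed $m$ and for large $n$, the bundle $E_i^n$ has no non-trivial $m$-dominated splitting, since a limit would refine the finest splitting of $K$. The claim then follows from the theorem of Bonatti, Gourmelon and Vivier, applied to $E^n_i$, and from Franks' lemma. The other bundles are not modified.

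We keep the notations $E_j$ and $T_j\subset E_j$ for the corresponding subspaces over $O$. The splitting is dominated for $g$, and $\bigoplus_jT_j$ is $\eta$-close to $T\F$. Let $q\in O$, and let $R$ be the return map on $E_i(q)$. After a further small perturbation, $R$ is diagonalizable over $\mathbb C$ and its eigenvalues have a common modulus $\rho\ne1$. Indeed, each real Jordan block is cyclic, and a real polynomial with roots on a circle centered at $0$ is a limit of such polynomials with simple roots. The powers $(R/\rho)^s$, $s\in\Z$, are then bounded.

\medskip\noindent\underline{Turning the plane.} Choose unit vectors $v\in T_i(q)$ and $w\in E_i(q)$, with $w$ orthogonal to $T_i(q)$. Let $\Theta$ be a rotation of $E_i(q)$ which sends $v$ to $w$. For even $s$, the maps $\Theta\circ(R/\rho)^{-s}$ lie in a fixed compact subset of $GL^+(E_i(q))$. So we can write
\[\Theta\circ(R/\rho)^{-s}=W_s\cdots W_1,\]
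where the factors tend uniformly to the identity as $s\to\infty$. The maps $\Delta_t:=R^{t-s}W_tR^{s-t}$ also tend uniformly to the identity, and
\begin{equation}\label{turn}
(\Delta_sR)\cdots(\Delta_1R)=W_s\cdots W_1R^s=\rho^s\,\Theta.
\end{equation}
Fix $s$ large, and extend $\Delta_t$ by the identity on the other $E_j(q)$. Let $A$ be the two-sided sequence of differentials of $g$ along the orbit of $q$, modified by inserting $\Delta_t$ after the $t^{th}$ return, for $1\le t\le s$. It preserves the splitting, and it differs from the differential of $g$ at finitely many times.

As $\rho\ne1$, no iterate of $g$ is the identity near $q$. So there are points $x_l\to q$ whose iterates $g^t(x_l)$, $|t|\le l$, are distinct. By Franks' lemma, for large $l$ there is $g'_l\in\U_\eta$ which has the same orbit segment, and whose differential along it is modified by the $\Delta_t$ in the same way. Consider the planes $T\F_{g'_l}$ along this segment, and let $l\to\infty$ along a subsequence. We obtain an $A$-invariant sequence of $c$-planes $(P_t)_{t\in\Z}$ along $O$, all $2\eta$-close to $\bigoplus_jT_j$.

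Lemma \ref{flag}, applied forward and backward, gives
\[\dim(P_0\cap E_{\le i})\ge\sum_{j\le i}\dim T_j,\qquad\dim(P_0\cap E_{\ge i})\ge\sum_{j\ge i}\dim T_j.\]
Hence $\dim(P_0\cap E_i)\ge\dim T_i$. This subspace lies $O(\eta)$-close to $T_i$, so it contains a vector $O(\eta)$-close to $v$. By \eqref{turn}, after $s$ returns the plane $P_t$ contains a vector $O(\eta)$-close to $w$. But the distance from $w$ to $\bigoplus_jT_j$ is bounded below independently of $\eta$. This is a contradiction.
\end{proof}

\subsection{These bundles are consecutive}
We now use that the plane fields $T\F_g$ are integrable.

\begin{lemm}\label{interval}
The set $I$ is an interval.
\end{lemm}
\begin{proof}
Suppose that $a<b<e$, with $a,e\in I$ and $b\notin I$. Put $N:=\bigoplus_{j\notin I}E_j$. Fix $z\in K$ and a small $\eta$. We identify a neighborhood of $z$ with a neighborhood of $0$ in $T_zM$, and use a norm for which the $E_j(z)$ are orthogonal. Choose orthonormal coordinates adapted to the splitting. Let $x_a$, $x_b$, $x_e$ be one coordinate on each of $E_a(z)$, $E_b(z)$, $E_e(z)$, and let $w$ be the basis vector corresponding to $x_b$.

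Let $P$ be a plane at $z$ which is the graph of $\Gamma:T_z\F\to N(z)$. Suppose that all its positive iterates are $\eta$-close to $T\F$. By Lemma \ref{flag}, we have $\dim(P\cap E_{\le a})\ge\dim(T_z\F\cap E_{\le a})$. The projection along $N$ embeds the first space in the second, so it is onto, and $\Gamma(E_a)\subset E_{\le a}$. Together with the same argument for $f^{-1}$, this gives:
\begin{itemize}
\item[$(+)$] if the positive iterates of $P$ are $\eta$-close to $T\F$, then $x_b\circ\Gamma$ vanishes on $E_a$,
\item[$(-)$] if the negative iterates of $P$ are $\eta$-close to $T\F$, then $x_b\circ\Gamma$ vanishes on $E_e$.
\end{itemize}

By domination, no iterate of $f$ is the identity near $z$. So there are points $z_l\to z$ and radii $r_l\to0$ such that the iterates $f^t(B_l)$, $|t|\le l$, of the ball $B_l:=B(z_l,4r_l)$ are disjoint. Let $\chi$ be a smooth function supported in $B(0,4)$ and equal to $1$ on $B(0,3)$. Put
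\[\Psi_l(z_l+x):=z_l+x+\epsilon\,\chi(x/r_l)\,\frac{x_ax_e}{r_l}\,w,\qquad g_l:=f\circ\Psi_l.\]
The $C^1$-distance from $g_l$ to $f$ is $O(\epsilon)$. We fix $\epsilon>0$ so small that $g_l\in\U_\eta$ for all large $l$.

Let $S_l$ be the plaque of $\F_{g_l}$ through $z_l$, and let $S'_l:=\Psi_l(S_l)$. In coordinates centered at $z_l$, both are graphs of small slope over $T_z\F$. Let $u_l$ and $u'_l$ be the $x_b$-components of these graphs, restricted to the square $[0,r_l]^2$ in the coordinates $(x_a,x_e)$. Then
\begin{equation}\label{mixed}
u'_l-u_l=\epsilon\,x_ax_e/r_l.
\end{equation}

For $1\le t\le l$, we have $g_l^{-t}=f^{-t}$ and $g_l^t=f^t\circ\Psi_l$ on $B_l$. So the first $l$ negative $f$-iterates of a tangent plane of $S_l\cap B_l$ are tangent to $\F_{g_l}$, and hence $\eta$-close to $T\F$. The same holds for the first $l$ positive $f$-iterates of a tangent plane of $S'_l\cap B_l$. Applying $(-)$ and $(+)$ to all limits of such planes, we see that
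\[\frac{\partial u_l}{\partial x_e}\to0\quad\text{and}\quad\frac{\partial u'_l}{\partial x_a}\to0,\quad\text{uniformly on the square.}\]
Therefore the mixed difference $u(r_l,r_l)-u(r_l,0)-u(0,r_l)+u(0,0)$ is $o(r_l)$, both for $u=u_l$ and for $u=u'_l$. By \eqref{mixed}, these two numbers differ by $\epsilon r_l$. This is a contradiction.
\end{proof}

\subsection{Proof of conclusions 1 and 2}
Conclusion 1 is contained in the following proposition.

\begin{prop}\label{dom}
There is a dominated splitting $T_ZM=N^-\oplus T\F\oplus N^+$. For small $\eta$ and for $g$ close to $f$, its continuation along any $g$-orbit which stays near $Z$ has the form $N^-_g\oplus T\F_g\oplus N^+_g$.
\end{prop}
\begin{proof}
By Lemmas \ref{blocks} and \ref{interval}, each $K\in\mathcal K$ has a dominated splitting with middle bundle $T\F$. It extends to the maximal invariant set in a small compact neighborhood of $K$. There the invariant bundle $T\F$ is close to the middle bundle. By Lemma \ref{flag}, applied forward and backward, it is equal to it. As $\mathcal K$ is compact, $Z$ is covered by finitely many of these maximal invariant sets.

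The splittings agree on the overlaps. Indeed, since $c>0$, the space $N^-(x)$ is the set of vectors $v$ such that $\|Tf^tv\|\cdot\|(Tf^t|T_x\F)^{-1}\|\to0$ as $t\to+\infty$, and $N^+(x)$ has a similar description. So they define a dominated splitting over $Z$.

The last assertion follows from (P1) and Lemma \ref{flag} in the same way.
\end{proof}

\begin{proof}[Proof of conclusion 2]
The conclusion is clear for $x\in\Omega$. Let $x$ be wandering, and suppose that a nonzero linear form $p$ vanishes on $E^{cs}(x)+E^{cu}(x)$. Choose $w$ with $p(w)=1$, and a linear form $\ell$ which is nonzero on $T_x\F$. Fix a small $\eta$. Let $\Psi$ be a diffeomorphism fixing $x$, supported in a wandering neighborhood of $x$, with
\[T_x\Psi(v)=v+\delta\,\ell(v)\,w.\]
For small $\delta>0$ we can arrange that $g:=f\circ\Psi\in\U_\eta$.

Let $P:=T_x\F_g$. The negative $f$-iterates of $P$ and the positive $f$-iterates of $T_x\Psi(P)$ are $\eta$-close to $T\F$. Hence $P\subset E^{cu}(x)$ and $T_x\Psi(P)\subset E^{cs}(x)$. Applying $p$, we find that $\ell$ vanishes on $P$. This is impossible, since $P$ is $\eta$-close to $T_x\F$.
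\end{proof}

\section{Proof of the hyperbolicity of the normal eigenvalues}\label{sec:star}
We fix a small $\eta$, and a neighborhood $\U\subset\U_\eta$ of $f$ such that Proposition \ref{dom} applies to all periodic orbits of all $g\in\U$. The \emph{normal eigenvalues} of such an orbit are those of the return map on $N^-_g\oplus N^+_g$.

\begin{prop}\label{star}
No periodic orbit of any $g\in\U$ has a normal eigenvalue of modulus one.
\end{prop}

Recall that a point of a topological space has \emph{Cantor-Bendixson rank} $\beta$ if it is an isolated point of the $\beta^{th}$ derived set. This notion depends only on the germ of the space at the point. In a second countable space, the ranks which occur are bounded by a countable ordinal. On the other hand, each countable ordinal is the rank of $0$ in some compact subset of $\R$.

\begin{lemm}\label{rank}
There is a countable ordinal $\beta_0$ as follows. Let $g\in\U$ and $g^n(q)=q$, and suppose that $1$ is not an eigenvalue of $Tg^n|T_q\F_g$. Then the rank of $q$ in $\Fix(g^n)$, if it is defined, is less than $\beta_0$.
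\end{lemm}
\begin{proof}
Fix a finite atlas $(U_i)$ of $\F$, with projections $p_i:U_i\to\Sigma_i$ onto the spaces of plaques. As $\eta$ is small, we may assume that every ball of radius $2\eta$ is contained in some $U_i$.

Each point of $U_i\cap f^{-1}(U_j)$ has a neighborhood on which $p_j\circ f=\tau\circ p_i$, where $\tau$ is a homeomorphism between open subsets of $\Sigma_i$ and $\Sigma_j$. Countably many of these neighborhoods suffice to cover the sets $U_i\cap f^{-1}(U_j)$. Let $\mathcal T$ be the countable set of finite compositions of the corresponding maps $\tau$. The fixed set of each element of $\mathcal T$ is second countable. So a countable ordinal $\beta_0$ exceeds all the ranks which occur in these fixed sets. It depends only on $f$ and $\F$.

Let $g$ and $q$ be as in the statement. Put $g^*:=h^{-1}\circ g\circ h$ and $x_t:=h^{-1}(g^tq)$. Choose charts $U_{i_t}\supset B(x_t,2\eta)$, with $i_n=i_0$. By (P2),
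\[p_{i_{t+1}}\circ g^*=p_{i_{t+1}}\circ f\quad\text{near }x_t.\]
So the germ induced by $g^{*n}$ on the space of plaques at $x_0$ is a germ of an element of $\mathcal T$. Through $h$, it is conjugate to the germ $\tau_q$ induced by $g^n$ on the space of $\F_g$-plaques at $q$.

In a chart of $\F_g$ at $q$, we can write $g^n(x,t)=(\phi(x,t),\tau_q(t))$. The partial derivative $\partial_x\phi$ is continuous, and at $q$ it does not have the eigenvalue $1$. By the implicit function theorem with a continuous parameter, the equation $\phi(x,t)=x$ has near $q$ a unique solution $x(t)$, which is continuous in $t$. Thus the germ of $\Fix(g^n)$ at $q$ is homeomorphic to a germ of $\Fix(\tau_q)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{star}]
Suppose that a periodic orbit of $g\in\U$ has a normal eigenvalue of modulus one. By domination, no eigenvalue along $T\F_g$ has modulus one. By Proposition \ref{dom}, this remains true after the small perturbations made below.

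By Franks' lemma, we may assume that $g$ is linear in charts near the orbit, and that the normal eigenvalue is a root of unity. We replace the periodic point by a nearby point of the corresponding real eigenspace, and apply Franks' lemma again. We obtain a point $q$, of least period $n$, and coordinates $(s,y)\in\R\times\R^{d-1}$ centered at $q$, such that
\[g^n(s,y)=(s,Ly).\]
Here $1$ is an eigenvalue neither of $L$ nor of $Tg^n|T_q\F_g$.

Let $S\subset\R$ be a compact set in which $0$ has rank $\beta_0$. Let $\psi\ge0$ be a smooth function whose zero set is $S$. Let $\Psi$ be a diffeomorphism, supported in a small neighborhood of $q$, and equal near $q$ to $(s,y)\mapsto(s+\epsilon\psi(s),y)$. For small $\epsilon>0$, we can arrange that $g':=g\circ\Psi\in\U$.

The orbit of $q$ and the differential along it are unchanged, so $T_q\F_{g'}=T_q\F_g$. Near $q$, the fixed set of $g'^n$ is $S\times\{0\}$. Hence $q$ has rank $\beta_0$ in it, which contradicts Lemma \ref{rank}.
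\end{proof}

\section{Proof of the decomposition of the nonwandering set}\label{sec:dec}
We study the bundle $N^+$. The statements for $N^-$ follow by considering $f^{-1}$.

\subsection{The setting}
The \emph{type} of a periodic orbit of $g\in\U$ is the number of eigenvalues of modulus less than one of the return map on $N^+_g$, counted with multiplicity. By Proposition \ref{star}, the type does not change when a periodic orbit varies continuously with $g\in\U$.

If the type is positive, then by domination all the eigenvalues on $N^-_g\oplus T\F_g$ have modulus less than one. So \emph{the orbits of positive type are hyperbolic}.

By Franks' lemma, Ma\~n\'e's lemma applies to two families of periodic sequences, for $g$ in a smaller neighborhood of $f$. The first consists of the restrictions of $Tg$ to $N^+_g$ along all periodic orbits. The second consists of the differentials $Tg$ along the periodic orbits of positive type.

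Therefore a periodic orbit of type $i$ carries a splitting $E\oplus G$, where $G\subset N^+_g$ has codimension $i$ in $N^+_g$. These splittings are uniformly dominated. The second inequality of \eqref{period} holds on $G$. If $i\ge1$, the first one holds on $E$.

\begin{lemm}\label{limit}
Let $O_n$ be periodic orbits of type $i$ of diffeomorphisms $g_n\to f$. Suppose that they converge to $K$, and that their equidistributed measures converge to $\mu$. Then $K$ has a dominated splitting $E\oplus G$, where $G\subset N^+$ has codimension $i$ in $N^+$. Moreover $\|Tf^{-t}|G\|$ tends to zero exponentially on a set of positive $\mu$-measure.
\end{lemm}
\begin{proof}
The splitting is the limit of those of the $O_n$. If the periods are bounded, then $K$ is a periodic orbit of $f$, and $G$ is expanded along it by Proposition \ref{star}. Otherwise, we average the logarithm of \eqref{period} over the initial point and pass to the limit. We get $\int\log\|Tf^{-m}|G\|\,d\mu\le\log\lambda<0$, and conclude by Birkhoff's theorem.
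\end{proof}

Let $X_i$ be the closure of the set of periodic points of $f$ of type $i$. Put
\[B_j:=\bigcup_{i>j}X_i\qquad(0\le j\le d).\]
We shall prove the following by decreasing induction on $j$.
\begin{itemize}
\item[$(H_j)$] The set $B_j$ is a finite disjoint union of basic sets.
\end{itemize}
This is trivial for $j=d$, since $B_d$ is empty. Under $(H_j)$, the unstable bundle of $B_j$ is a subbundle of $N^+$ of codimension greater than $j$. In particular, all the periodic points in $B_j$ have type greater than $j$.

\subsection{Isolation of the exceptional sets}
Assume $(H_j)$ and write $B:=B_j$. Let $U$ be the union of small disjoint compact isolating neighborhoods of its basic sets. We choose them so that, for $g$ close to $f$, every $g$-orbit contained in $U$ stays in the interior of one of them, and belongs to the hyperbolic continuation of the corresponding basic set.

\begin{lemm}\label{count}
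For every neighborhood $V$ of $B$, if $g$ is close enough to $f$, then all its periodic orbits of type greater than $j$ are contained in $V$.
\end{lemm}
\begin{proof}
We may assume that $V=U$, by taking $U$ small. Join $g$ to $f$ by a path $(g_s)$ of diffeomorphisms close to $f$. Let $O$ be a periodic orbit of $g$ of type greater than $j$. It is hyperbolic, so it has a local continuation along the path. At a limit parameter we find again a periodic orbit of the same type, by Proposition \ref{star}, and this orbit is hyperbolic. Hence $O$ has a continuation along the whole path, which ends at an orbit of $f$ contained in $B$.

By the choice of $U$, the set of parameters for which the continuation is contained in $U$ is open and closed. So $O\subset U$.
\end{proof}

\begin{lemm}\label{mass}
There is no sequence of periodic orbits $O_n\not\subset U$ of diffeomorphisms $g_n\to f$ whose equidistributed measures converge to a measure carried by $B$.
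\end{lemm}
\begin{proof}
By Lemma \ref{count}, we may assume that the $O_n$ have a common type $i\le j$. By Lemma \ref{limit}, at some point of $B$ there is a subspace of codimension $i$ in $N^+$ which is exponentially contracted by $f^{-1}$. It is contained in the unstable space, whose codimension in $N^+$ is greater than $j$. This is absurd.
\end{proof}

\begin{lemm}\label{cycle}
If $g$ is close enough to $f$, it has no cycle through basic sets of $B$ near which it coincides with $f$.
\end{lemm}
\begin{proof}
Let $(x_s)$ be such a cycle for $g$, through $\Lambda_1,\dots,\Lambda_l$. We may assume that the orbits of the $x_s$ are distinct. None of them is contained in $U$. Fix $n$ so large that the orbit of $x_s$ is very close to $\Lambda_s$ up to time $-n$, and very close to $\Lambda_{s+1}$ from time $n$ on.

For large $t$, consider the pseudo-orbit which follows the orbit of $x_s$ from time $n$ to time $t$, then a long orbit segment in the transitive set $\Lambda_{s+1}$, and then the orbit of $x_{s+1}$ from time $-t$ to time $-n$. We can make its two jumps tend to zero as $t\to\infty$. By the shadowing lemma, it is shadowed by a true orbit segment, at a distance which tends to zero.

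These segments, together with the pieces of the orbits of the $x_s$ between the times $-n$ and $n$, form a periodic pseudo-orbit. It has $2l$ jumps, whose sizes tend to zero. They occur near fixed points of $M$ belonging to the orbits of the $x_s$, and these points are isolated in the union of these orbits with the $\Lambda_s$. So the jumps can be removed by composing $g$ with small translations, cut off in fixed disjoint balls.

We obtain diffeomorphisms tending to $g$, with periodic orbits not contained in $U$, whose equidistributed measures accumulate only on measures carried by $B$. If there were such maps $g$ arbitrarily close to $f$, this would contradict Lemma \ref{mass}.
\end{proof}

\begin{lemm}\label{open}
The set $B$ is open in $\Omega$.
\end{lemm}
\begin{proof}
Suppose that points $x_n\in\Omega\setminus B$ converge to a basic set $\Lambda\subset B$. The orbit of $x_n$ is not contained in the isolating neighborhood of $\Lambda$. As $x_n$ is nonwandering, there are arbitrarily long orbit segments which begin and end arbitrarily close to $x_n$. Such segments follow any given finite piece of the future orbit of $x_n$, and any given finite piece of its past orbit. So they can be chosen to leave the isolating neighborhood.

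By Hayashi's connecting lemma, some $g$ arbitrarily close to $f$, and equal to $f$ near $\Lambda$, has a cycle through $\Lambda$. This contradicts Lemma \ref{cycle}.
\end{proof}

\subsection{The induction and the proof of conclusion 3}
We still assume $(H_j)$. Put $Y_j:=X_j$ if $j\ge1$, and $Y_0:=\Omega\setminus B_0$. By Lemma \ref{open}, this is a compact invariant set disjoint from $B_j$. It carries a dominated splitting $E\oplus G$, where $G$ has codimension $j$ in $N^+$. For $j=0$ we have $G=N^+$. For $j\ge1$ the splitting is obtained by continuity from the periodic points.

\begin{lemm}\label{expand}
The bundle $G$ is uniformly expanded over $Y_j$.
\end{lemm}
\begin{proof}
Let $\mu$ be an ergodic measure on $Y_j$. By the ergodic closing lemma, it is a limit of measures on periodic orbits of diffeomorphisms $g_n\to f$. We may assume that these orbits have a common type $i$. As $\mu$ is not carried by $B_j$, Lemma \ref{count} gives $i\le j$.

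By Lemma \ref{limit} and ergodicity, the support of $\mu$ has a dominated splitting whose last bundle $G'$ has codimension $i$ in $N^+$, and has only positive Lyapunov exponents. The bundles $G$ and $G'$ are nested, so $G\subset G'$.

Thus the exponents on $G$ are positive for every ergodic measure on $Y_j$. It is classical that this implies uniform expansion (see \cite{Ma88}).
\end{proof}

Suppose that $j\ge1$. The periodic orbits of $f$ of type $j$ satisfy the first inequality of \eqref{period} on $E$. By Pliss's lemma \cite{Pl}, each of them with large period contains a point whose stable manifold has uniform size. By Lemma \ref{expand}, their unstable manifolds have uniform size. Two such points which are close enough are homoclinically related. The orbits of type $j$ with bounded period are finite in number. So the periodic orbits of type $j$ fall into finitely many classes for the homoclinic relation.

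Homoclinically related orbits have the same unstable dimension. The dimension of $N^+$ is constant on a homoclinic class, because the class is transitive. So the type is preserved by the homoclinic relation, and $X_j$ is a finite union of homoclinic classes.

By the theorem of Bonatti, Gan and Yang, each of these classes is hyperbolic. Hyperbolic homoclinic classes are basic sets, and two of them are equal or disjoint. This proves $(H_{j-1})$.

By induction, $(H_0)$ holds. So $B_0$ is a finite union of exceptional basic sets of stable type. It is open in $\Omega$ by Lemma \ref{open}, and it has no cycle by Lemma \ref{cycle}. By Lemma \ref{expand}, the bundle $N^+$ is uniformly expanded over $\Omega\setminus B_0$.

Applying this to $f^{-1}$, we get a finite union $B'_0$ of exceptional basic sets of unstable type. It is open in $\Omega$, it has no cycle, and $N^-$ is uniformly contracted over $\Omega\setminus B'_0$. The sets $B_0$ and $B'_0$ are disjoint, since $T\F$ is contracted over the first and expanded over the second. Conclusion 3 follows, with $\Omega_0:=\Omega\setminus(B_0\cup B'_0)$. \qed

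\subsection{Proof of conclusion 4}
Let $\Lambda$ be an exceptional set, say of stable type. We choose the metric so that $\|Tf|T\F\|<\lambda<1$ on a neighborhood of $\Lambda$. Let $q\in\Lambda$ be periodic, with orbit $O$.

Suppose that $y\in\Lambda\setminus\{q\}$ is joined to $q$ by a leaf path of small length $\rho$. The orbit $(y_t)_{t\in\Z}$ of $y=y_0$ converges to $O$ along the leaves. So $y$ is not periodic, and it is not accumulated by its future orbit.

Let $W$ be the strong stable manifold of $O$ tangent to $N^-\oplus T\F$. It consists of the points whose orbits converge to $O$ faster than $\sigma^t$. Here $\sigma<1$ is a rate which separates the spectrum of $O$ on $N^-\oplus T\F$ from its spectrum on $N^+$. The manifold $W$ contains $y$. By domination, $T_yW=N^-(y)\oplus T_y\F$.

For $g$ close to $f$, let $\varphi_g:\Lambda\to M$ be the hyperbolic continuation. We first show that persistence keeps $\varphi_g(y)$ in the plaque of $\varphi_g(q)$, and then we push it out of this plaque.

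\medskip\noindent\underline{The continuation respects the plaques.} Take $\eta$ much smaller than $\rho$, and let $g\in\U_\eta$ be close to $f$. For $x\in\Lambda$, put $z_t:=h(f^tx)$. By (P2), the points $g(z_t)$ and $z_{t+1}$ are at distance $O(\eta)$ in a leaf of $\F_g$. By (P1), the map $g$ contracts the leaves of $\F_g$ near $\Lambda$ by the factor $\lambda$.

So, for a constant $C$ independent of $\eta$, the map $g$ sends the closed leaf ball of radius $C\eta$ at $z_t$ into the one at $z_{t+1}$. These balls therefore contain a full orbit of $g$. It stays close to the $f$-orbit of $x$, so by expansiveness it is the orbit of $\varphi_g(x)$. Thus $\varphi_g(x)$ is at leaf distance at most $C\eta$ from $h(x)$.

The points $h(y)$ and $h(q)$ are joined by a leaf path of $\F_g$ of diameter at most $\rho+2\eta$. We conclude that
\begin{equation}\label{same}
\varphi_g(y)\text{ and }\varphi_g(q)\text{ are at distance at most }4\rho\text{ in a leaf of }\F_g.
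\end{equation}

\medskip\noindent\underline{The perturbation.} As $\Lambda$ is exceptional, there is a unit vector $v\in N^+(y)$ in the stable space $E^s(y)$. Let $r>0$ be small, so that the closed ball $B(y,r)$ is disjoint from the closure of $\{y_t:t\ge1\}$. Let $X$ be a smooth vector field supported in this ball, with $X(y)=v$ and $\|X\|\le2$. Let $(\Psi_\delta)$ be its flow, and put $g_\delta:=\Psi_\delta\circ f$.

For small $\delta$, the map $g_\delta$ is equal to $f$ near $O$. So $\varphi_{g_\delta}(q)=q$, and $T\F_{g_\delta}=T\F$ along $O$ by Proposition \ref{dom}. By \eqref{same}, the future $g_\delta$-orbit of $y(\delta):=\varphi_{g_\delta}(y)$ converges to $O$ along the leaves of $\F_{g_\delta}$, hence faster than $\sigma^t$. This orbit stays close to $(y_t)_{t\ge0}$, so it is an orbit of $f$. Therefore $y(\delta)$ lies in a fixed small disk of $W$ around $y$.

By the implicit function theorem in the space of bounded sequences, $y(\delta)$ is differentiable in $\delta$. Its derivative at $0$ is the term $\xi_0$ of the unique bounded solution of
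\[\xi_{t+1}=Tf(\xi_t)+X(y_{t+1}).\]
We have $X(y_t)=0$ for $t\ge1$. Denoting by $X^s$ the stable component of $X$, we get
\[\xi_0=v+\sum_{t\ge1}Tf^t\big(X^s(y_{-t})\big).\]
As $y$ is not periodic, the first $t\ge1$ with $y_{-t}\in B(y,r)$ tends to infinity as $r\to0$. So the sum tends to zero with $r$. For small $r$, the vector $\xi_0$ is then close to $v$, and it does not belong to $N^-(y)\oplus T_y\F=T_yW$. This contradicts the fact that $y(\delta)\in W$.

Hence a small plaque of $q$ meets $\Lambda$ only at $q$. This completes the proof of Theorem \ref{Main}. \qed

\end{document}
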